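# Global regularity for the 2D fractional Boussinesq equations in the whole subcritical range

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Boussinesq equations on $\mathbb R^2$ with velocity dissipation $\Lambda^\alpha$ and thermal diffusion $\Lambda^\beta$. We prove global regularity for large data whenever $\alpha+\beta>1$. On the critical line $\alpha+\beta=1$ we lower the best known threshold from $\alpha>0.637\ldots$ to $\alpha>\sqrt{13}-3=0.605\ldots$. For these $\alpha$ we also treat slightly supercritical $\beta$, in a range depending on the size of the data. The proof combines pointwise lower bounds for the fractional dissipation with entropy estimates for the adjoint of the vorticity equation.

## 1. Introduction

Let $\Lambda=(-\Delta)^{1/2}$, $\nu,\kappa>0$ and $0<\alpha,\beta<2$. We study the system

$$
\partial_tu+u\cdot\nabla u+\nu\Lambda^\alpha u+\nabla\Pi=\theta e_2,\qquad \nabla\cdot u=0,\qquad \partial_t\theta+u\cdot\nabla\theta+\kappa\Lambda^\beta\theta=0 \tag{B}
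$$

on $\mathbb R^2$. It is called subcritical, critical or supercritical according as $\alpha+\beta>1$, $\alpha+\beta=1$ or $\alpha+\beta<1$ [9].

### Previous results

Hmidi, Keraani and Rousset [7, 8] proved global regularity at the endpoints $(\alpha,\beta)=(1,0)$ and $(0,1)$. For $0<\alpha,\beta<1$, even the subcritical problem has remained open.

*Subcritical range.* Constantin and Vicol [3] treated $\beta>2/(2+\alpha)$. The best results are due to Stefanov, Wu, Xu and Ye. They settled $\alpha+\beta>1$ for $\alpha>2/3$ in [16]. In [17] they treated

$$
\beta\ge\frac{4-2\alpha}{4+\alpha}\quad\text{for }\alpha\le\sqrt{13}-3,\qquad 
\beta>\max\Big\{\frac{4-6\alpha}{\alpha},\frac{2-\alpha-2\alpha^2}{2\alpha}\Big\}\quad\text{for }\sqrt{13}-3<\alpha\le\tfrac23 .
$$

For example, $\alpha=1/2$ required $\beta\ge2/3$. Both [17] and [12] single out subcritical exponents near $(1/2,1/2)$ as an open case.

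*Critical line.* Large-data global regularity was proved for $\alpha>0.913\ldots$ in [9], for $\alpha>0.798\ldots$ in [15], and for $\alpha>10/13$ in [18]. The current record, due to Li, Wu, Xu and Ye [12], is $\alpha>(\sqrt{57}-5)/4=0.637\ldots$.

*Supercritical range.* Eventual regularity is known for some exponents [10, 18].

### New results

Throughout, $s>2$, $(u_0,\theta_0)\in H^s(\mathbb R^2)$ and $\nabla\cdot u_0=0$. We say that the solution is *global* if the unique local solution extends to $C([0,\infty);H^s)$.

**Theorem 1.** *If $0<\alpha,\beta<2$ and $\alpha+\beta>1$, then the solution of (B) is global.*

**Theorem 2.** *Let $\sqrt{13}-3<\alpha<1$.*

*(a) If $\beta=1-\alpha$, then the solution of (B) is global.*

*(b) For every $R_0>0$ there is $\eta_0=\eta_0(\alpha,\nu,\kappa,s,R_0)>0$ such that the solution is global whenever $1-\alpha-\eta_0\le\beta<1-\alpha$ and $\|u_0\|_{H^s}+\|\theta_0\|_{H^s}+\|\theta_0\|_{L^1}\le R_0$.*

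Theorem 1 settles the subcritical problem. We do not settle the critical line for $0<\alpha\le\sqrt{13}-3$.

### Method

We start from the approach of Coti Zelati and Vicol [5] to supercritical SQG, which builds on [2, 3]. They bound the pointwise dissipation $2f\Lambda^\sigma f-\Lambda^\sigma(f^2)$ from below and use it to absorb singular terms at a maximum point.

In (B), the singular term $\partial_1\theta$ appears in the vorticity equation, while the dissipation that could absorb it belongs to the temperature equation. We therefore replace the maximum point by a probability density $p$ solving the adjoint of the vorticity equation, and test both equations against $p$. The entropy of $p$ controls $\alpha/2$ derivatives of $\sqrt p$, at a cost that is only logarithmic in $\|\nabla u\|_\infty$. The pointwise dissipation of $\theta$ controls $\beta/2$ derivatives of $\theta$ in $L^2(p\,dx)$. Together they bound $\|\nabla u\|_\infty$ by a power of itself smaller than one.

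The use of entropy goes back to Nash [14]. Testing against adjoint solutions is inspired by Kiselev and Nazarov [11] and by Evans [6]. Theorem 2 also uses the finite-difference Hölder estimate of [2, 5] and the combined unknown of [7, 9].

## 2. Preliminaries

### Local theory and conventions

We use the standard local theory (see [1, 13], and [12, 17] for its use in this setting). There is a unique maximal solution in $C([0,T^*);H^s)$, with $u\in L^2_{loc}H^{s+\alpha/2}$ and $\theta\in L^2_{loc}H^{s+\beta/2}$, and

$$
T^*<\infty\quad\Longrightarrow\quad\int_0^{T^*}\big(\|\nabla u\|_\infty+\|\nabla\theta\|_\infty\big)\,dt=\infty. \tag{2.1}
$$

Since this criterion does not depend on $s$, the solution lies in every $H^m$ for $0<t<T^*$. We restart at a small positive time, at most doubling the $H^s$ norm of the data. We may thus assume $u,\theta\in C^1([0,T^*);H^m)$ for all $m$. The maximum principle [4] and the energy inequality give

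$$
\|\theta(t)\|_q\le\|\theta_0\|_q\quad(1\le q\le\infty),\qquad \|u(t)\|_2\le\|u_0\|_2+\int_0^t\|\theta\|_2\,dt'. \tag{2.2}
$$

Fix $T<T^*$, and fix $R$ with

$$
\|u_0\|_{H^s}+\|\theta_0\|_{H^s}+\sup_{[0,T]}\|u\|_2\le R .
$$

Set

$$
\Omega=3+\sup_{[0,T]}\|\nabla u\|_\infty,\qquad \ell=\log\Omega,\qquad N=\Omega^{1/\beta},\qquad M=\Omega^{(1+\varepsilon)/\alpha},
$$

where $\varepsilon\in(0,1)$ will be chosen later. All estimates below are on $[0,T]$.

Constants may depend on $\alpha,\beta,\nu,\kappa,s,R,\varepsilon$, but never on $\Omega$. They depend on $T$ only in Sections 4 and 5, where they are bounded for bounded $T$. In Sections 2 and 3 they are locally uniform in $\beta\in(0,2)$. In particular,

$$
\|\theta\|_\infty+\|\nabla\theta_0\|_\infty+\|\nabla u_0\|_\infty\lesssim1,\qquad \|u\|_\infty\lesssim\Omega .
$$

Write $\omega=\partial_1u_2-\partial_2u_1$ and

$$
\mathcal A=\partial_t+u\cdot\nabla+\nu\Lambda^\alpha,\qquad \mathcal B=\partial_t+u\cdot\nabla+\kappa\Lambda^\beta .
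$$

Then $\mathcal A\omega=\partial_1\theta$ and $\mathcal B\theta=0$.

Let $\delta_yf(x)=f(x+y)-f(x)$ and $\langle x\rangle=(1+|x|^2)^{1/2}$. For a kernel $m$ and $K>0$, let $m_K(x)=K^2m(Kx)$.

Fix a smooth radial $\chi$ that equals $1$ for $|\xi|\le1/2$ and $0$ for $|\xi|\ge1$. Put $S_K=\chi(D/K)$ and $P_K=S_{2K}-S_K$. Sums over $K$ run over $1,2,4,\dots$, so that $S_1+\sum_KP_K$ is the identity. Bernstein's inequalities give

$$
\|\nabla u\|_\infty\lesssim1+\sum_K\|P_K\omega\|_\infty,\qquad \|P_K\omega_0\|_\infty+K\|P_K\theta_0\|_\infty\lesssim K^{2-s}. \tag{2.3}
$$

Since $\nabla\cdot u=0$, we have the commutator formula

$$
[u\cdot\nabla,m_K*]f(x)=\int(u(x)-u(y))\cdot\nabla m_K(x-y)f(y)\,dy. \tag{2.4}
$$

For a Schwartz kernel $m$, this is bounded by $C\Omega\|f\|_\infty$.

### Lower bounds for the dissipation

For $0<\sigma<2$ and scalar or vector $f$, recall from [4] that

$$
D_\sigma[f](x):=c_\sigma\int\frac{|\delta_yf(x)|^2}{|y|^{2+\sigma}}\,dy=2f\cdot\Lambda^\sigma f-\Lambda^\sigma|f|^2 .
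$$

If $m$ is Schwartz, then $|m_K(y)|\lesssim K^{-\sigma}|y|^{-2-\sigma}$. The Cauchy–Schwarz inequality therefore gives the pointwise bound

$$
\Big|m_K*f-f\int m\Big|^2\lesssim K^{-\sigma}D_\sigma[f]. \tag{2.5}
$$

Write $\nabla\theta=(\nabla\theta-S_K\nabla\theta)+\nabla S_K\theta$, and note that the kernel of $\nabla S_K$ has integral zero. By (2.5) and $\|\theta\|_\infty\lesssim1$,

$$
|\nabla\theta|^2\lesssim K^{-\beta}D_\beta[\nabla\theta]+K^2\min\{1,K^{-\beta}D_\beta[\theta]\}.
$$

Replacing $K$ by a large multiple of $K$, we obtain, for every $A\ge1$ and $K>0$,

$$
\kappa D_\beta[\nabla\theta]\ge AK^\beta|\nabla\theta|^2-C_AK^{2+\beta}\min\{1,K^{-\beta}D_\beta[\theta]\}. \tag{2.6}
$$

This refines the nonlinear lower bound of [3] by retaining $D_\beta[\theta]$ in the error term. We will use it together with

$$
\mathcal B|\nabla\theta|^2+\kappa D_\beta[\nabla\theta]\le2\Omega|\nabla\theta|^2, \tag{2.7}
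$$

which follows by differentiating $\mathcal B\theta=0$.

**Lemma 2.1.**

*(i) We have $\|\nabla\theta\|_\infty\lesssim N$. Hence $\|P_K\theta\|_\infty\lesssim\min\{1,N/K\}$.*

*(ii) If $f\in C^1([0,T];L^2)$ has Fourier support in $K/2\le|\xi|\le2K$, then*

$$
\|f(t)\|_\infty\le\|f(0)\|_\infty+CK^{-\alpha}\sup_{[0,T]}\|\mathcal Af\|_\infty .
$$

*Proof.* (i) Take $K=N$ and $A=3$ in (2.6). Then (2.7) gives

$$
\mathcal B|\nabla\theta|^2+\Omega|\nabla\theta|^2\le C\Omega N^2,
$$

and the maximum principle applies.

(ii) Since $S_{K/2}f=0$, (2.5) gives $D_\alpha[f]\gtrsim K^\alpha f^2$. The identity $\mathcal A(f^2)+\nu D_\alpha[f]=2f\mathcal Af$ then yields

$$
\mathcal A(f^2)+cK^\alpha f^2\le CK^{-\alpha}|\mathcal Af|^2 .
$$

Apply the maximum principle again. ∎

By (2.1) and part (i), to rule out blowup it suffices to bound $\Omega$ uniformly as $T\uparrow T^*$.

## 3. The adjoint density

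Let $\psi(x)=c\langle x\rangle^{-2-\alpha}$, normalized so that $\int\psi=1$. Then

$$
|\nabla^k\psi|\le C_k\langle x\rangle^{-k}\psi,\qquad |\Lambda^\sigma\psi|\le C_\sigma\psi\quad(\alpha\le\sigma<2). \tag{3.1}
$$

For the second bound, split the integral defining $\Lambda^\sigma\psi(x)$ at $|y|=\langle x\rangle/2$. The inner part is $O(\langle x\rangle^{-\sigma}\psi)$ by Taylor's formula. The outer part is $O(\langle x\rangle^{-\sigma}\psi+\langle x\rangle^{-2-\sigma})$.

**Lemma 3.1.** *There is $c_0=c_0(\alpha)>0$ such that $\|P_K\omega\|_\infty\lesssim\|\psi_M*\omega\|_\infty$ for all $K\le c_0M$.*

*Proof.* Let $g=P_K\omega$. By Bernstein's inequality and dominated convergence, if $c_0$ is small then

$$
\|g-\psi_M*g\|_\infty\le\|g\|_\infty\int\psi(y)\min\{2,Cc_0|y|\}\,dy\le\tfrac12\|g\|_\infty .
$$

Thus $\|g\|_\infty\le2\|P_K(\psi_M*\omega)\|_\infty$. ∎

Fix $(x_0,t_0)\in\mathbb R^2\times[0,T]$. Let $p$ solve the linear backward problem

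$$
\partial_tp+u\cdot\nabla p-\nu\Lambda^\alpha p=0\quad\text{on }[0,t_0],\qquad p(x,t_0)=\psi_M(x-x_0). \tag{3.2}
$$

This problem is well posed in every $H^m$. All estimates below are uniform in $(x_0,t_0)$.

We first record qualitative bounds. Their constants depend on $u$, $M$, $T$ and $x_0$, and they enter no later estimate. By (3.1), the functions $e^{\pm C(t_0-t)}\psi$ are a supersolution and a subsolution in reversed time. Hence $p$ is bounded above and below by positive multiples of $\psi$, and the solution operator is bounded in the norm $\|f/\psi\|_\infty$. Differentiating (3.2) and iterating Duhamel's formula gives $|\nabla^kp|\le C_k\psi$. The splitting used for (3.1), now at $|y|=1$ and $|y|=\langle x\rangle/2$, then gives $|\Lambda^\alpha\nabla^kp|+|\partial_t\nabla^kp|\le C_k\psi$.

In particular, $\log p$ grows logarithmically, and $\nabla\log p$ is bounded together with all its derivatives. These facts justify the differentiations and integrations by parts below.

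For smooth $f$ with bounded derivatives and at most logarithmic growth,

$$
\frac d{dt}\int fp\,dx=\int(\mathcal Af)\,p\,dx. \tag{3.3}
$$

Taking $f=1$ shows that $p(t)$ is a probability density. Taking $f=\omega$ gives, for $0\le t_1\le t_0$,

$$
\psi_M*\omega(x_0,t_0)=\int\omega(t_1)p(t_1)\,dx+\int_{t_1}^{t_0}\!\!\int\partial_1\theta\;p\,dx\,dt. \tag{3.4}
$$

Define

$$
E(t)=\int D_\alpha[\sqrt p\,]\,dx=2\|\Lambda^{\alpha/2}\sqrt p\|_2^2,\qquad I(t)=\int\frac{|\nabla p|^2}{p}\,dx=4\|\nabla\sqrt p\|_2^2 .
$$

By Plancherel's theorem,

$$
\|\delta_y\sqrt p\|_2^2\lesssim\min\{|y|^\alpha E,\ |y|^2I\}. \tag{3.5}
$$

**Lemma 3.2 (entropy).** *We have $\displaystyle\int_{t_1}^{t_0}E\,dt\lesssim\ell+t_0-t_1$.*

*Proof.* Since $(a-b)(\log a-\log b)\ge4(\sqrt a-\sqrt b)^2$,

$$
\frac d{dt}\int p\log p\,dx=\frac{\nu c_\alpha}2\iint\frac{\delta_yp\;\delta_y\log p}{|y|^{2+\alpha}}\,dy\,dx\ge2\nu E .
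$$

At time $t_0$ we have $\int p\log p\le\log\|\psi_M\|_\infty\le C\ell$. It remains to bound the entropy from below at time $t_1$.

Let $V(x)=\log\langle(x-x_0)/\Omega\rangle$. The function $\Lambda^\alpha\log\langle x\rangle$ is bounded, because $\log\langle x\rangle$ has bounded second derivatives and $|\delta_y\log\langle x\rangle|\le\log(1+|y|)$. Therefore

$$
|\mathcal AV|\lesssim\Omega^{-1}\|u\|_\infty+\Omega^{-\alpha}\lesssim1 .
$$

Also $\int Vp(t_0)\lesssim1$, so (3.3) gives $\int Vp(t_1)\lesssim1+t_0-t_1$. Jensen's inequality, with the probability density $\varrho=c\,\Omega^{-2}e^{-3V}$, now yields

$$
\int p(t_1)\log p(t_1)\ge\int p(t_1)\log\varrho\ge-C(\ell+t_0-t_1).\qquad∎
$$

**Lemma 3.3 (Fisher information).** *We have $\displaystyle\int_{t_1}^{t_0}I\,dt\lesssim M^{2-\alpha}(\ell+t_0-t_1)$.*

*Proof.* Let $\zeta=\nabla\log p$ and $J=\int D_\alpha[\zeta]\,p\,dx$. Then $I'=\int(2\zeta\cdot\nabla\partial_tp-|\zeta|^2\partial_tp)$.

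The drift contributes $-2\int p\,\zeta_i\zeta_j\,\partial_iu_j$ to $I'$. Since $\nabla p=p\zeta$, the diffusion contributes

$$
\nu\int p\,\big(2\zeta\cdot\Lambda^\alpha\zeta-\Lambda^\alpha|\zeta|^2\big)=\nu J .
$$

Thus

$$
-I'+\nu J\le2\Omega I. \tag{3.6}
$$

We claim the following analogue of (2.6), valid for every $K>0$:

$$
I\lesssim K^{-\alpha}J+K^{2-\alpha}E. \tag{3.7}
$$

Fix $\varphi\in C_c^\infty(B_1)$ with $\int\varphi^2=1$. For $z\in\mathbb R^2$ set $\phi(x)=K\varphi(K(x-z))$, and put

$$
g=\sqrt p,\qquad A=\int\phi^2p,\qquad\bar\zeta=A^{-1}\int\phi^2p\,\zeta,\qquad\bar g=\int\phi^2g\le A^{1/2}.
$$

Then

$$
\int\phi^2p|\zeta|^2=\int\phi^2p|\zeta-\bar\zeta|^2+A|\bar\zeta|^2. \tag{3.8}
$$

The first term on the right does not decrease if $\bar\zeta$ is replaced by any other constant vector, for instance $\zeta(y)$. Averaging in $y$, we bound it by

$$
\iint\phi(x)^2\phi(y)^2p(x)|\zeta(x)-\zeta(y)|^2\,dx\,dy .
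$$

For the second term, integration by parts gives

$$
A\bar\zeta=\int\phi^2\nabla(g^2-\bar g^2)=-2\int\phi\,(g+\bar g)(g-\bar g)\nabla\phi .
$$

Since $\|\phi(g+\bar g)\|_2\le2A^{1/2}$, the Cauchy–Schwarz and Jensen inequalities give

$$
A|\bar\zeta|^2\le16\iint|\nabla\phi(x)|^2\phi(y)^2|g(x)-g(y)|^2\,dx\,dy .
$$

Now integrate (3.8) in $z$. We have $\int\phi(x)^2dz=1$ and

$$
\int\big(\phi(x)^2+K^{-2}|\nabla\phi(x)|^2\big)\phi(y)^2\,dz\lesssim K^2\mathbf 1_{|x-y|\le2/K}\lesssim K^{-\alpha}|x-y|^{-2-\alpha}.
$$

This proves (3.7).

Taking $K$ to be a large multiple of $M$ in (3.7) gives $\nu J\ge3M^\alpha I-CM^2E$. As $\Omega\le M^\alpha$, (3.6) becomes

$$
-I'+M^\alpha I\le CM^2E .
$$

Integrate this over $[t_1,t_0]$, and use $I(t_0)\lesssim M^2$ and Lemma 3.2. ∎

Since $|\int\partial_1\theta\,p|\le\|\theta\|_\infty\|\nabla p\|_1\lesssim I^{1/2}$, Lemma 3.3 implies

$$
\Big|\int_{t_1}^{t_0}\!\!\int\partial_1\theta\;p\Big|\lesssim(t_0-t_1)^{1/2}M^{1-\alpha/2}(\ell+t_0-t_1)^{1/2}. \tag{3.9}
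$$

## 4. The main estimate

Estimate (3.9) does not use the thermal diffusion. We now bring it in.

**Proposition 4.1.** *Let $0<\alpha,\beta\le1$. Put $\gamma=\max\{\alpha,\beta\}$, $\mu=\min\{\alpha,\beta\}$ and $Q=\Omega^{(1+\varepsilon)/\gamma}$. Then*

$$
\Big|\int_0^{t_0}\!\!\int\partial_1\theta\;p\,dx\,dt\Big|\lesssim Q^{1-\mu}\ell^3 .
$$

*Proof.* Let $\Phi(y)=\langle y\rangle^{-6}$, so that $\Phi*\Phi\lesssim\Phi$. Define the finite quantities

$$
X=Q^{\gamma-\mu}\ell+\int_0^{t_0}\!\!\int D_\beta[\theta]\,p\,dx\,dt,
$$

$$
a_K^2=\int_0^{t_0}\!\!\iint\Phi_K(y)|\delta_y\theta(x)|^2p(x)\,dy\,dx\,dt,\qquad 
b_K^2=\int_0^{t_0}\!\!\int\Phi_K(y)\|\delta_y\sqrt p\|_2^2\,dy\,dt .
$$

The definition of $D_\beta$, together with (3.5) and Lemma 3.2, gives

$$
a_K^2\lesssim K^{-\beta}X,\qquad b_K^2\lesssim K^{-\alpha}\ell. \tag{4.1}
$$

**Step 1: a bilinear estimate.** Let $f$ be $\theta$ or $\theta^2$, so that $|\delta_yf|\lesssim|\delta_y\theta|$. Let $\mathcal D$ be one of $\partial_1$, $\Lambda^\alpha$, $\Lambda^\beta$, and let $\sigma$ be its order. We claim that

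$$
\Big|\int_0^{t_0}\!\!\int(\mathcal DP_Kf)\,p\Big|\lesssim K^\sigma a_Kb_K. \tag{4.2}
$$

The symbol of $\mathcal DP_1$ is smooth and supported in an annulus. We can therefore write $\mathcal DP_Kf=K^\sigma n_K*g$ with $g=m_K*f$, where $m$ and $n$ are Schwartz, both have integral zero, and $n$ is even. Then

$$
\int(n_K*g)\,p=\iint n_K(y)\,g(x)\big(\sqrt{p(x+y)}+\sqrt{p(x)}\big)\,\delta_y\sqrt p(x)\,dy\,dx .
$$

By Cauchy–Schwarz and a change of variables, the left side of (4.2) is at most

$$
CK^\sigma b_K\Big(\int_0^{t_0}\!\!\iint\Phi_K(y)\big(g(x-y)^2+g(x)^2\big)p(x)\,dy\,dx\,dt\Big)^{1/2}.
$$

Because $\int m=0$, we have $g(x-y)=\int m_K(-y-z)\,\delta_zf(x)\,dz$. Hence, for every $y$ including $y=0$,

$$
g(x-y)^2\lesssim\int\Phi_K(y+z)|\delta_z\theta(x)|^2\,dz .
$$

Since $\Phi_K*\Phi_K\lesssim\Phi_K$, this proves (4.2).

**Step 2: a gain at high frequencies.** We claim that

$$
a_Kb_K\lesssim K^{-(\alpha+\beta)/2}\min\{1,Q/K\}^{1-\gamma/2}(X\ell)^{1/2}. \tag{4.3}
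$$

By (4.1), we only need to consider $K>Q$.

*Case $\alpha\ge\beta$.* Here $Q=M$. By (3.5) and Lemma 3.3, $b_K^2\lesssim K^{-2}Q^{2-\alpha}\ell$. Together with the bound on $a_K$ in (4.1), this gives (4.3).

*Case $\alpha<\beta$.* Here

$$
\Omega\le Q^\beta,\qquad\|\nabla\theta\|_\infty\lesssim Q,\qquad Q^{-\alpha}\ell\le Q^{-\beta}X. \tag{4.4}
$$

Introduce the smoothed probability density $w=\psi_Q*p$. By (3.2),

$$
\partial_tw+u\cdot\nabla w-\kappa\Lambda^\beta w=[u\cdot\nabla,\psi_Q*]p+(\nu\Lambda^\alpha\psi_Q-\kappa\Lambda^\beta\psi_Q)*p .
$$

By (2.4), (3.1) and $p>0$, the right side is bounded in absolute value by $C(\Omega+Q^\alpha+Q^\beta)w\lesssim Q^\beta w$. Testing (2.7) against $w$ therefore gives

$$
\frac d{dt}\int|\nabla\theta|^2w+\kappa\int D_\beta[\nabla\theta]\,w\le C_1Q^\beta\int|\nabla\theta|^2w .
$$

Apply (2.6) at frequency $Q$ with $A=C_1+1$, and integrate in time. This yields

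$$
\int_0^{t_0}\!\!\int|\nabla\theta|^2w\lesssim1+Q^2\int_0^{t_0}\!\!\int\min\{1,Q^{-\beta}D_\beta[\theta]\}\,w. \tag{4.5}
$$

To compare $w$ and $p$, note that

$$
p(x+z)\le2p(x)+2|\delta_z\sqrt p(x)|^2,\qquad p(x)\le2p(x+z)+2|\delta_z\sqrt p(x)|^2. \tag{4.6}
$$

Averaging against $\psi_Q(z)\lesssim Q^{-\alpha}|z|^{-2-\alpha}$, we obtain

$$
w\le2p+CQ^{-\alpha}D_\alpha[\sqrt p\,],\qquad p\le2w+CQ^{-\alpha}D_\alpha[\sqrt p\,]. \tag{4.7}
$$

By the first inequality in (4.7), Lemma 3.2 and (4.4), the right side of (4.5) is at most

$$
C(1+Q^{2-\beta}X+Q^{2-\alpha}\ell)\lesssim Q^{2-\beta}X .
$$

The second inequality in (4.7), again with Lemma 3.2 and (4.4), then gives

$$
\int_0^{t_0}\!\!\int|\nabla\theta|^2p\lesssim Q^{2-\beta}X .
$$

By (4.6) and (3.5), it follows that for every $z\in\mathbb R^2$,

$$
\int_0^{t_0}\!\!\int|\nabla\theta(x+z)|^2p(x)\,dx\,dt\lesssim Q^{2-\beta}X+Q^2|z|^\alpha\ell\le Q^{2-\beta}X\,(1+Q^\alpha|z|^\alpha).
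$$

Finally, $|\delta_y\theta(x)|^2\le|y|^2\int_0^1|\nabla\theta(x+\lambda y)|^2d\lambda$. Hence, for $K>Q$,

$$
a_K^2\lesssim Q^{2-\beta}X\int\Phi_K(y)|y|^2(1+Q^\alpha|y|^\alpha)\,dy\lesssim K^{-2}Q^{2-\beta}X .
$$

Together with the bound on $b_K$ in (4.1), this gives (4.3).

**Step 3: summation.** For $\gamma\le\sigma\le1$, (4.3) implies

$$
\sum_KK^\sigma a_Kb_K\lesssim Q^{\sigma-(\gamma+\mu)/2}\ell^{3/2}X^{1/2}. \tag{4.8}
$$

Indeed, there are $O(\ell)$ terms with $K\le Q$, and for these the exponent of $K$ is $\sigma-(\gamma+\mu)/2\ge0$. For $K>Q$ the exponent is $\sigma-1-\mu/2<0$. For the remaining low frequencies we use $\|\mathcal DS_1f\|_\infty\lesssim\|f\|_2\lesssim1$.

The temperature equation gives

$$
\mathcal A(\theta^2)=-\kappa D_\beta[\theta]+(\nu\Lambda^\alpha-\kappa\Lambda^\beta)(\theta^2).
$$

Insert this in (3.3), and note that $0\le\int\theta^2p\lesssim1$. By (4.2), and (4.8) with $\sigma=\gamma$,

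$$
X\lesssim Q^{\gamma-\mu}\ell+Q^{(\gamma-\mu)/2}\ell^{3/2}X^{1/2}.
$$

Thus $X\lesssim Q^{\gamma-\mu}\ell^3$. Using (4.2) and (4.8) once more, now with $\sigma=1$, we conclude that

$$
\Big|\int_0^{t_0}\!\!\int\partial_1\theta\;p\Big|\lesssim1+Q^{1-(\gamma+\mu)/2}Q^{(\gamma-\mu)/2}\ell^3\lesssim Q^{1-\mu}\ell^3.\qquad∎
$$

## 5. Proof of Theorem 1

Suppose $T^*<\infty$. By (2.2), $R$ and all constants can be chosen independently of $T<T^*$.

**Low frequencies.** Use (3.4) with $t_1=0$. Its first term is at most $\|\omega_0\|_\infty$. We bound its second term by Lemma 2.1(i), by (3.9), or by Proposition 4.1, obtaining respectively

$$
\|\psi_M*\omega\|_\infty\lesssim
\begin{cases}
\Omega^{1/\beta}&\text{if }\beta>1,\\
\Omega^{(1+\varepsilon)(1/\alpha-1/2)}\ell^{1/2}&\text{if }\alpha>1,\\
\Omega^{(1+\varepsilon)(1-\mu)/\gamma}\ell^3&\text{if }\alpha,\beta\le1 .
\end{cases}
$$

In each case the exponent of $\Omega$ is less than $1$ at $\varepsilon=0$. In the last case this is exactly the hypothesis $\alpha+\beta>1$. We can therefore fix $\varepsilon>0$ so small that $\|\psi_M*\omega\|_\infty\lesssim\Omega^{1-\varepsilon}$. By Lemma 3.1,

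$$
\sum_{K\le c_0M}\|P_K\omega\|_\infty\lesssim\Omega^{1-\varepsilon}\ell .
$$

**High frequencies.** We have $\mathcal AP_K\omega=[u\cdot\nabla,P_K]\omega+\partial_1P_K\theta$. Lemma 2.1, (2.3) and (2.4) give

$$
\|P_K\omega\|_\infty\lesssim K^{2-s}+K^{-\alpha}\Omega^2+K^{-\alpha}\min\{K,N\}.
$$

Since $\alpha+\beta>1$, we can choose $\lambda\in(0,1)$ with $1-\alpha<\lambda<\beta$. Using $\min\{K,N\}\le K^{1-\lambda}N^\lambda$, we get

$$
\sum_{K>c_0M}\|P_K\omega\|_\infty\lesssim1+M^{-\alpha}\Omega^2+N^\lambda\lesssim\Omega^{1-\varepsilon}+\Omega^{\lambda/\beta}.
$$

**Conclusion.** By (2.3),

$$
\Omega\le C\big(\Omega^{1-\varepsilon}\log\Omega+\Omega^{\lambda/\beta}\big).
$$

Since $\lambda/\beta<1$, $\Omega$ is bounded uniformly in $T<T^*$. By Lemma 2.1(i), so is $\|\nabla\theta\|_\infty$. This contradicts (2.1). ∎

## 6. Proof of Theorem 2

Fix $\alpha\in(\sqrt{13}-3,1)$, and let $\beta=1-\alpha-\eta$ with $0\le\eta\le(1-\alpha)/2$. Then $\beta$ stays in a compact subset of $(0,1/2)$. All constants in this section are independent of $\eta$ and $T$.

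**Proposition 6.1.** *There is $\Omega_*=\Omega_*(\alpha,\nu,\kappa,s,R)$ such that $\Omega^\eta\le2$ implies $\Omega\le\Omega_*$.*

*Proof.* The hypothesis gives

$$
N^\eta\lesssim1,\qquad N^{1-\alpha}=N^{\beta+\eta}\lesssim\Omega. \tag{6.1}
$$

Set $K_1=\Omega^{(1-\varepsilon)/2}$ and $\tau=K_1^{-\alpha}\Omega^{2\varepsilon}$. Choose $\varepsilon=\varepsilon(\alpha)>0$ so small that

$$
\tau\le1,\qquad M^{1-2\alpha}\le\Omega^{-\varepsilon},\qquad\tau^{1/2}M^{1-\alpha/2}\le\Omega^{1-\varepsilon}. \tag{6.2}
$$

These are conditions on exponents of $\Omega$, and each holds strictly at $\varepsilon=0$. For the last one this reads $\frac1\alpha-\frac12-\frac\alpha4<1$, which is equivalent to $\alpha>\sqrt{13}-3$.

**Step 1: low frequencies.** We show that

$$
\|\psi_M*\omega\|_\infty\lesssim\Omega^{1-\varepsilon}\ell^{1/2}. \tag{6.3}
$$

We use (3.4) with $t_0-t_1\le\tau$. By (3.9) and (6.2), its second term satisfies the required bound. If $t_0\le\tau$, take $t_1=0$; the first term is then at most $\|\omega_0\|_\infty$.

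If $t_0>\tau$, Lemma 3.2 provides $t_1\in[t_0-\tau,t_0]$ with $E(t_1)\lesssim\ell/\tau$. By (3.5),

$$
\|\delta_yp\|_1\le2\|\delta_y\sqrt p\|_2\lesssim|y|^{\alpha/2}E^{1/2}.
$$

Also $\|S_{K_1}\omega\|_\infty\lesssim K_1^2\|u\|_2$. Hence, at time $t_1$,

$$
\Big|\int\omega p\Big|\le\|S_{K_1}\omega\|_\infty+\|\omega\|_\infty\|p-S_{K_1}p\|_1
\lesssim K_1^2+\Omega K_1^{-\alpha/2}(\ell/\tau)^{1/2}\lesssim\Omega^{1-\varepsilon}\ell^{1/2}.
$$

This proves (6.3).

**Step 2: splitting the velocity.** Let

$$
\mathcal T_K=\nu^{-1}\partial_1\Lambda^{-\alpha}P_K,\qquad G_K=P_K\omega-\mathcal T_K\theta .
$$

The forcing $\partial_1P_K\theta$ cancels in the equation for $G_K$, leaving

$$
\mathcal AG_K=[u\cdot\nabla,P_K]\omega-[u\cdot\nabla,\mathcal T_K]\theta+\kappa\Lambda^\beta\mathcal T_K\theta .
$$

By (2.4), the two commutators are $O(\Omega^2)$ and $O(\Omega K^{1-\alpha})$. Since $0<1-\alpha+\beta<1$, Lemma 2.1(i) and (6.1) bound the last term by

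$$
CK^{1-\alpha+\beta}\min\{1,N/K\}\lesssim N^{1-\alpha+\beta}\lesssim\Omega^2 .
$$

By Lemma 2.1(ii), (2.3) and (6.2),

$$
\sum_{K>c_0M}\|G_K\|_\infty\lesssim\sum_{K>c_0M}\big(K^{2-s}+\Omega^2K^{-\alpha}+\Omega K^{1-2\alpha}\big)\lesssim\Omega^{1-\varepsilon}. \tag{6.4}
$$

Write $u=v+W$, where

$$
W=\sum_{K>c_0M}\nabla^\perp\Delta^{-1}\mathcal T_K\theta,\qquad 
v=S_1u+\sum_{K\le c_0M}P_Ku+\sum_{K>c_0M}\nabla^\perp\Delta^{-1}G_K .
$$

Lemma 3.1, (6.3) and (6.4) give

$$
\|\nabla v\|_\infty\lesssim\Omega^{1-\varepsilon}\ell^{3/2}\lesssim\Omega^{1-\varepsilon/2}. \tag{6.5}
$$

The $K$-th term of $W$ is bounded by $CK^{-\alpha}(N/K)^\eta\lesssim K^{\beta-1}$. Therefore

$$
|\delta_hW|\lesssim\sum_KK^{\beta-1}\min\{1,K|h|\}\lesssim|h|^{1-\beta}.
$$

Combining this with (6.5), we find a constant $C_2$, independent of $\Omega$, such that

$$
|\delta_hu|\le C_2|h|^{1-\beta}\qquad\text{for }|h|\le h_0:=\Omega^{-(1-\varepsilon/2)/\beta}. \tag{6.6}
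$$

**Step 3: a Hölder bound with small exponent.** Following [2, 5], we show that there is $r\in(0,(1-\alpha)/2]$, independent of $\Omega$, such that

$$
[\theta(t)]_{C^r}\le\max\{[\theta_0]_{C^r},\,2\|\theta_0\|_\infty h_0^{-r}\}\lesssim h_0^{-r}. \tag{6.7}
$$

Let $q(x,h,t)=|h|^{-r}\delta_h\theta(x,t)$. Since $(\mathcal B+\delta_hu\cdot\nabla_h)\delta_h\theta=0$, we have

$$
(\mathcal B+\delta_hu\cdot\nabla_h)q^2+\kappa|h|^{-2r}D_\beta[\delta_h\theta]=-2r\,\frac{h\cdot\delta_hu}{|h|^2}\,q^2. \tag{6.8}
$$

The function $q$ tends to zero as $h\to0$ and as $|x|+|h|\to\infty$, uniformly on $[0,T]$. If the first inequality in (6.7) fails, $q^2$ therefore attains its maximum at a point with $t>0$ and $0<|h|<h_0$. At that point the first term of (6.8) is nonnegative, so (6.6) gives

$$
\kappa D_\beta[\delta_h\theta](x)\le2rC_2|h|^{-\beta}|\delta_h\theta(x)|^2. \tag{6.9}
$$

At the same point $[\theta(t)]_{C^r}=|q|$. Hence, for $K=c_1/|h|$ with $c_1$ a small absolute constant,

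$$
|S_K\delta_h\theta(x)|\le|h|\,\|\nabla S_K\theta\|_\infty\le C(K|h|)^{1-r}|\delta_h\theta(x)|\le\tfrac12|\delta_h\theta(x)| .
$$

Now (2.5) gives $D_\beta[\delta_h\theta](x)\ge c_2|h|^{-\beta}|\delta_h\theta(x)|^2$, with $c_2>0$ independent of $r$. This contradicts (6.9) once $2rC_2<\kappa c_2$, and (6.7) follows.

**Step 4: conclusion.** By (6.7) and Lemma 2.1(i),

$$
\|\nabla W\|_\infty\lesssim\sum_KK^{1-\alpha}\min\{(Kh_0)^{-r},N/K\}.
$$

Split the sum at $K_2=N\Omega^{\varepsilon r}$. Since $K_2h_0\ge Nh_0=\Omega^{\varepsilon/(2\beta)}\ge\Omega^\varepsilon$, both parts are $O(K_2^{1-\alpha}\Omega^{-\varepsilon r})$. By (6.1),

$$
\|\nabla W\|_\infty\lesssim N^{1-\alpha}\Omega^{-\alpha\varepsilon r}\lesssim\Omega^{1-\alpha\varepsilon r}.
$$

Together with (6.5), this gives $\Omega\le C(\Omega^{1-\varepsilon/2}+\Omega^{1-\alpha\varepsilon r})$, which bounds $\Omega$. ∎

*Proof of Theorem 2(a).* Here $\eta=0$, so the hypothesis of Proposition 6.1 holds automatically. If $T^*<\infty$, then by (2.2) one value of $R$ works for all $T<T^*$. Proposition 6.1 and Lemma 2.1(i) then contradict (2.1). ∎

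*Proof of Theorem 2(b).* Splitting the Fourier integral at a radius proportional to $\|\theta\|_2/\|\theta\|_1$ gives Nash's inequality

$$
\|\theta\|_2^{2+\beta}\le C\|\theta\|_1^\beta\|\Lambda^{\beta/2}\theta\|_2^2 .
$$

Since $\|\theta\|_1\le R_0$, the energy identity for $\theta$ gives $\frac d{dt}\|\theta\|_2\le-c\|\theta\|_2^{1+\beta}$. Hence

$$
\|\theta(t)\|_2\le C(1+t)^{-1/\beta}\le C(1+t)^{-2},
$$

uniformly in $\eta$. By (2.2), we can choose $R=R(\alpha,\kappa,R_0)$ independently of $T$ and $\eta$.

Write $\Omega=\Omega(T)$, which is a continuous nondecreasing function of $T$. Enlarge $\Omega_*$ so that $\Omega(0)\le\Omega_*$ for all admissible data. Choose $\eta_0\in(0,(1-\alpha)/2]$ with $(2\Omega_*)^{\eta_0}\le2$.

For $\eta\le\eta_0$, Proposition 6.1 shows that $\Omega(T)\le2\Omega_*$ implies $\Omega(T)\le\Omega_*$. By continuity, $\Omega(T)\le\Omega_*$ for all $T<T^*$. Lemma 2.1(i) and (2.1) give $T^*=\infty$. ∎
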